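\documentclass[a4paper,12pt]{amsproc}
\usepackage{amssymb,amsthm,amsfonts}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fg}{\mathfrak g}
\newcommand{\al}{\alpha}
\newcommand{\ha}{\hat\alpha}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\hd}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\pf}{\par\smallskip Proof.\ }

\title[The isomorphism problem for affine Hecke algebras]
{The Isomorphism Problem for Affine Hecke Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when two complex affine Hecke algebras $H_p$ and $H_q$ of the same root datum are isomorphic, Morita equivalent or derived equivalent. For an irreducible root system of rank at least two this happens exactly when $p=q^{\pm1}$, except in type $B_2$, where there are further isomorphisms. No root of unity is excluded. We also answer Iwahori's question for arbitrary unequal parameters, and classify all affine Hecke algebras with positive parameters.
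\end{abstract}

\maketitle

A semisimple complex Hecke algebra of a finite Weyl group is isomorphic to the group algebra, so it does not remember its parameter. Iwahori's question for an affine Hecke algebra $H_q$ is whether, likewise, $H_q\cong H_1$. For the weight lattice of an irreducible root system of rank at least two, Shoji and Xi \cite{SX} gave a negative answer for all $q\ne1$, apart from $q$ of order $11$ or $13$ in type $E_8$. They record that Casselman had an unpublished proof for $p$-adic groups and that Lusztig knew the result. Aubert, Baum, Plymen and Solleveld \cite[\S9]{ABPS} showed that for $SL_3$ and $|q|\neq1$ the two algebras are not even Morita equivalent. They conjectured the same for every root system containing non-perpendicular roots.

In this paper we find exactly how much of $q$ is remembered by $H_q$, and by its derived category. This removes the exceptions in \cite{SX} and proves the conjecture. The cocenter of the algebra singles out a divisor in the spectrum of the center. The main step is to show that an isomorphism of centers which respects this divisor is triangular for the dominance order. The problem then reduces to three plane curves.

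\section{Affine Hecke algebras}

\hd{1.1.} Let $(X,R,Y,R^\vee)$ be a root datum, with $R$ reduced and nonempty. Let $\Pi$ be a set of simple roots and $W_0$ the Weyl group. The group $W=W_0\ltimes X$ is the semidirect product of the Coxeter group $W_0\ltimes\Z R$ and the group $\Omega$ of elements of length zero. We write $S$ for the set of Coxeter generators and $m_{st}$ for the order of $st$.

A \emph{parameter function} is a map $q:S\to\C^*$ with $q_s=q_t$ whenever $s,t$ are conjugate in $W$. The algebra $H(W,q)$ has a $\C$-basis $T_w$ $(w\in W)$, with $(T_s-q_s)(T_s+1)=0$ for $s\in S$ and $T_wT_{w'}=T_{ww'}$ when the lengths add. For constant $q$ we denote it by $H_q$. Isomorphisms and equivalences are always $\C$-linear. For a number $q\neq-1$ put
$$r(q)=\frac{q-1}{q+1}.$$

\hd{Theorem 1.2.} Put $d=2$ if $R$ has a component of type other than $A_1$ and $B_2$, put $d=0$ if all components have type $A_1$, and put $d=4$ otherwise. For $p,q\in\C^*$ the following are equivalent.

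(a) $H_p$ and $H_q$ are isomorphic.

(b) $H_p$ and $H_q$ are Morita equivalent.

(c) $H_p$ and $H_q$ are derived equivalent.

(d) Either $p=q=-1$, or $p,q\ne-1$ and $r(p)^d=r(q)^d$ (with $0^0=1$).

\medskip
{\it Remark.} For $d=2$, condition (d) says $p=q^{\pm1}$. In type $B_2$ one also has $H_q\cong H_p$ for $p=(iq+1)/(q+i)$, $q\neq\pm i$. In both cases $H_q$ is equivalent to $H_1$ only for $q=1$.

The question of when $H_p\cong H_q$ is due to Xi, who treated type $A_1$, and type $A_2$ with $p=1$ \cite[11.7]{X}. Yan \cite{Ya} solved it in type $A_2$. The preprint \cite{Yu} states the answer $p=q^{\pm1}$ in type $A_n$ and says that the other types are similar. We do not use these results.

\hd{1.3.} Call a parameter function \emph{regular} if it does not take the value $-1$, and in that case write $r_s=r(q_s)$. An \emph{edge} is an ordered pair $(s,t)$ in $S$ with $m_{st}\in\{3,4,6\}$. To an edge we attach the number
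$$c_{st}=r_s^2\quad(m_{st}=3,6),\qquad\qquad c_{st}=r_s^2r_t^2\quad(m_{st}=4).$$
Objects belonging to a second algebra $H'=H(W',q')$ will carry a prime.

\hd{Theorem 1.4.} Let $q$ be any parameter function. If $q$ is regular and all $c_{st}$ vanish, then $H(W,q)\cong\C[W]$. Otherwise $H(W,q)$ is not derived equivalent to $\C[W]$.

\hd{Theorem 1.5.} Let $H=H(W,q)$ and $H'=H(W',q')$ come from root data with $R\cap2X=\emptyset$ and $R'\cap2X'=\emptyset$. Assume that $q$ is regular, and that $q,q'$ are real and positive on all components of type $\tilde G_2$. Then isomorphism, Morita equivalence and derived equivalence of $H$ and $H'$ are each equivalent to the following condition.

$(*)$ $q'$ is regular, and there is a group isomorphism $\sigma:W'\to W$ with $\sigma(S')=S$ and $c'_{st}=c_{\sigma(s)\sigma(t)}$ for all edges $(s,t)$.

\medskip
{\it Remark.} The assumption on the root data is only a normalization, see 1.6. So the theorem covers all affine Hecke algebras with positive parameters. The assumption on $\tilde G_2$ cannot be dropped, see 5.4. Apart from Theorem 1.2, we do not compare two algebras which both have a parameter $-1$.

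\hd{1.6.} We recall Bernstein's description of $H=H(W,q)$ from \cite[\S3]{L} and \cite[Ch.~4]{M}. Let $\Theta=\C[X]$, with basis $\theta_x$ $(x\in X)$, and let $T=\Spec\Theta$. For $\al\in\Pi$ put $q_\al=q_{s_\al}$.

If $\al^\vee\in2Y$, then $\al$ is a short root of a direct factor $SO_{2n+1}$ of the root datum, and $s_\al$ is an end of a component $\tilde C_n$ of $S$ $(n\ge1)$. These are exactly the components $\tilde C_n$ whose ends are not conjugate in $W$. We then put $\ha=2\al$ and let $q^*_\al$ be the parameter of the other end. If $\al^\vee\notin2Y$, our convention is $\ha=\al$ and $q_\al^*=1$. Choose $a,b$ with $ab=q_\al$ and $a/b=q_\al^*$, and set
$$n_\al=(a\theta_{\ha/2}-1)(b\theta_{\ha/2}+1),\qquad G_\al=\frac{n_\al}{\theta_{\ha}-1}.$$
Thus $n_\al=q_\al\theta_\al-1$ when $\ha=\al$. Extend these definitions $W_0$-equivariantly to $R$. Each $G_\al$ is a rational function of $\theta_\al$ which is finite and nonzero at $0$ and $\infty$.

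\smallskip
(a) (Bernstein) The center of $H$ is $Z=\Theta^{W_0}$, and $H$ is a free $\Theta$-module of rank $|W_0|$. Sending $T_{s_\al}+1$ to $N_\al=G_\al(1-s_\al)$ identifies $H$ with the subalgebra of $\End_Z(\Theta)$ generated by $\Theta$ and the $N_\al$, $\al\in\Pi$.

\smallskip
Suppose we halve all roots lying in $2X$ and give the new reflections the parameter $1$. This changes neither $W$ nor the $G_\al$, hence does not change $H$. This is the normalization in Theorem 1.5.

\hd{1.7.} The $\ha$ form a root system $\hat R$ with Weyl group $W_0$, whose coroots $\ha^\vee$ are primitive in $Y$. Hence the fixed locus of $s_\al$ in $T$ is $\{\theta_{\ha}=1\}$. An element $w\ne1$ which fixes a divisor pointwise is a reflection. We obtain:

\smallskip
(a) In codimension one, $T\to T/W_0$ is ramified exactly along the divisors $\theta_{\ha}=1$, with index two.

\smallskip
Our arguments concern the central element
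$$\delta=\prod_{\al\in R}n_\al .$$
With $x_\al=\theta_{\ha/2}+\theta_{-\ha/2}$, $A=a+a^{-1}$ and $B=-b-b^{-1}$, we have
\begin{equation}\label{AB}
n_\al n_{-\al}=-q_\al(x_\al-A)(x_\al-B),\qquad A-B=\frac{(q_\al+1)(q_\al^*+1)}a .
\end{equation}

\section{Some explicit isomorphisms}

We present $H$ by involutions, in the spirit of Etingof and Rains \cite{ER}.

\hd{Lemma 2.1.} Let $q,q'$ be regular parameter functions for $W$ with $c_{st}=c'_{st}$ for all edges. Then $H(W,q)\cong H(W,q')$.

\pf Write $T_s=\frac12(q_s+1)(r_s+u_s)$. The quadratic relation becomes $u_s^2=1$. Fix $s\neq t$ and put $h=u_su_t+u_tu_s+2r_sr_t$, which commutes with $u_s$ and $u_t$. Both $(r_s+u_s)(r_t+u_t)$ and $(r_t+u_t)(r_s+u_s)$ are roots of $x^2-hx+(1-r_s^2)(1-r_t^2)$. The braid relations therefore take the form
\begin{align*}
[u_s,u_t]&=0&&(m_{st}=2),\\
u_su_tu_s-u_tu_su_t+r_s^2(u_s-u_t)&=0&&(m_{st}=3),\\
h\,[u_s,u_t]&=0&&(m_{st}=4),\\
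\bigl(h^2-(1-r_s^2)(1-r_t^2)\bigr)[u_s,u_t]&=0&&(m_{st}=6).
\end{align*}
The algebra $H(W,q)$ is the crossed product of the algebra so presented with $\Omega$, which permutes the $u_s$.

Modulo conjugacy in $W$, the bonds of label $4$ or $6$ in the Coxeter graph form a disjoint union of paths. So there are signs $\ve_s$, constant on conjugacy classes, with $r'_sr'_t=\ve_s\ve_tr_sr_t$ on all these bonds. Then $u_s\mapsto\ve_su'_s$, $T_\omega\mapsto T_\omega$ $(\omega\in\Omega)$ matches the two presentations. \qed

\section{The cocenter}

The idea of using Hochschild homology as a module over the center comes from \cite[\S9]{ABPS}. We need only the cocenter $H/[H,H]$. The reduction to rank one below follows \cite[\S8]{L}. A related discriminant is computed in \cite{P}.

\hd{Lemma 3.1.} Let $\fp$ be a prime of height one in $Z$. The torsion submodule of $(H/[H,H])_\fp$ has length $\ord_\fp\delta$.

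\pf Let $O$ be the completed strict henselization of $Z_\fp$. A subscript $O$ will denote base change from $Z$, which preserves the length in question. The ring $\Theta_O$ is a product of discrete valuation rings, permuted transitively by $W_0$.

At most one pair of opposite roots is constant on a prime divisor of $T$. So we can choose a maximal ideal $t$ of $\Theta_O$ and $\al\in\Pi$ such that $n_\beta$ and $\theta_{\hat\beta}-1$ are units at $t$ for all roots $\beta\ne\pm\al$. By 1.7 the stabilizer of $t$ lies in $\{1,s_\al\}$. Let $e\in\Theta_O$ be the idempotent with support $\{t,s_\al t\}$, and put
$$E=e\Theta_O,\qquad\Lambda=E\oplus EN_\al\subset\End_O(E)\cong M_2(O).$$
Let $D=\{w\in W_0\mid w\al>0\}$. The idempotents $e_w=wew^{-1}$ $(w\in D)$ are orthogonal with sum $1$. We claim that
\begin{equation}\label{mat}
H_O=\bigoplus_{w,w'\in D}w\Lambda w'^{-1}\cong M_{|D|}(\Lambda).
\end{equation}
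Let $w\in D$ and $\beta\in\Pi$. If $w\al=\beta$, then $N_\beta e_w=wN_\al ew^{-1}$. Otherwise $s_\beta w\in D$, and $G_\beta$ is a unit on the supports of $e_w$ and $e_{s_\beta w}$. This gives the inclusion $\subset$. In the second case $e_{s_\beta w}N_\beta e_w=-G_\beta s_\beta e_w$, so $s_\beta e_w\in H_O$. By induction on the length, $we$ and $ew^{-1}$ lie in $H_O$ for all $w\in D$. This proves \eqref{mat}.

The ring $E$ is either $O\times O$, or a ramified quadratic extension of $O$. By 1.7, $\theta_{\ha}-1$ is a unit in the first case and a uniformizer in the second. In both cases $\End_O(E)=E\oplus E(\theta_{\ha}-1)^{-1}(1-s_\al)$. Hence the colength of $\Lambda$ in $M_2(O)$ is
$$\ell=\operatorname{length}(E/n_\al E)=\ord_O(n_\al n_{-\al})=\ord_\fp\delta .$$
Write $\Lambda=O\oplus\Lambda^0$, where $\Lambda^0\subset\mathfrak{sl}_2(O)$ has colength $\ell$. The bracket $\bigwedge^2\mathfrak{sl}_2(O)\to\mathfrak{sl}_2(O)$ is bijective, so $[\Lambda^0,\Lambda^0]$ has colength $2\ell$. The torsion of $\Lambda/[\Lambda,\Lambda]=O\oplus\Lambda^0/[\Lambda^0,\Lambda^0]$ thus has length $\ell$. By \eqref{mat} this module is the cocenter of $H_O$. \qed

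\hd{Corollary 3.2.} The divisor of $\delta$ on $\Spec Z$ is reduced if and only if $q$ is regular. If $H$ and $H'$ are derived equivalent, there is an isomorphism $\psi:Z'\to Z$ with $\psi(\delta')\in Z^\times\delta$. In that case $q$ is regular if and only if $q'$ is.

\pf Suppose $\ha=\al$. The zeros of $n_\al n_{-\al}$ on $T$ are simple for $q_\al\ne\pm1$ and double for $q_\al=\pm1$. By 1.7(a) they are ramified for $q_\al=1$ and unramified for $q_\al=-1$. Suppose $\ha=2\al$. Then all double zeros of $x_\al-A$ and $x_\al-B$ are ramified, so their product has reduced divisor in the quotient exactly when $A\neq B$. The first assertion now follows from \eqref{AB}.

A derived equivalence of algebras over a field induces isomorphisms of Hochschild cohomology and homology which respect the cup and cap products \cite{Ri,AK}. In degree zero we get $\psi$ and a $\psi$-semilinear isomorphism of cocenters. As $Z$ is normal, Lemma 3.1 gives the rest. \qed

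\hd{3.3.} We now lift such a $\psi$ to polynomial rings. Let $X_0=X^{W_0}$, and let $P\subset\Q R$ be the weight lattice of $\hat R$. Write $x\in X$ as $x^0+\bar x$ with $x^0\in\Q X_0$ and $\bar x\in P$. The $\bar x$ form a sublattice $\bar X$ of finite index in $P$. Let $k$ be an algebraic closure of the fraction field of $\C[\Q X_0]$. The formula $\theta_x=\theta_{x^0}\theta_{\bar x}$ embeds $\Theta$ in $k[\bar X]$, and $k\otimes_{\C[X_0]}Z=k[\bar X]^{W_0}$.

The units of $Z$ are the nonzero multiples of the $\theta_x$, $x\in X_0$. So $\psi$ maps $\C[X_0']$ onto $\C[X_0]$. We extend this map to an isomorphism $k'\to k$, and use it to identify the two fields. There is a linear isomorphism $\mu_0:\Q X_0'\to\Q X_0$ with
\begin{equation}\label{central}
\psi(\theta_x)\in\C^*\theta_{\mu_0(x)}\qquad(x\in\Q X'_0).
\end{equation}

Statement 1.7(a) holds for both lattices $\bar X$ and $P$. Hence the finite map
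$$\mathbb A^n_k=\Spec k[P]^{W_0}\to\Spec k[\bar X]^{W_0}$$
is \'etale in codimension one. By purity it is \'etale over the smooth locus $U$ of the target. The preimage of $U$ has complement of codimension at least two in $\mathbb A^n_k$, so it is the universal \'etale covering of $U$. The same holds for $H'$. By uniqueness of universal coverings we get:

\smallskip
(a) $\psi$ extends to a $k$-isomorphism $\psi:k[P']^{W_0'}\to k[P]^{W_0}$, and $\psi(\delta')\in k^*\delta$.

\section{Leading terms}

In this section and the next, all parameter functions are regular. For a character $\tau:P\to k^*$, let $o_\al$ be the order of $G_\al$, as a function of $\theta_\al$, at the point $\tau(\al)$. For $\Sigma\subset R$ put $o(\Sigma)=\sum_{\al\in\Sigma}o_\al$.

The next lemma is a weak form, valid also at roots of unity, of the bound of Heckman and Opdam \cite{HO} on pole orders. In the simply laced case we use the tangent space argument of Richardson and Vinberg, see \cite{V}.

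\hd{Lemma 4.1.} Let $\Sigma\subset R$ be an irreducible subsystem of rank $n$, not of type $F_4$ or $G_2$. Then $o(\Sigma)<2n$.

\pf We distinguish two cases.

\hd{Types $A_n,D_n,E_n$ $(n\ge2)$.} Here $G_\al=(q\theta_\al-1)/(\theta_\al-1)$ for a single number $q$. If $q=1$ then $o(\Sigma)=0$, so we may assume $q^2\ne1$. Let $\fg$ be the simple Lie algebra of $\Sigma$, and let $\fg_z$ be the $z$-eigenspace of the inner automorphism given by $\tau$. Then $o(\Sigma)=\dim\fg_q-\dim\fg_1+n$.

For $x\in\fg_q$ we have $[\fg,x]\cap\fg_q=[\fg_1,x]$. So each adjoint orbit meets $\fg_q$ in dimension at most $\dim\fg_1$. The same holds for the nilpotent cone, which is a finite union of orbits. This cone is defined by $n$ homogeneous invariants. One of them is the Killing form, which vanishes on $\fg_q$ since $q^2\neq1$. Hence $\dim\fg_q\le\dim\fg_1+n-1$.

\hd{Types $A_1,B_n,C_n$.} The system $\hat\Sigma$ consists of the $\pm\ve_i\pm\ve_j$ and either the $\pm2\ve_i$ $(n\ge1)$ or the $\pm\ve_i$ $(n\ge3)$. Let $q$ be the parameter of the roots $\pm\ve_i\pm\ve_j$, with $q=1$ if $n=1$. For the root on the ray of $\ve_i$, the function $G_\al$ is a constant multiple of
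$$(z-f)(z-g)/(z^2-1),\qquad z=\theta_{\ve_i},$$
where $g\ne f^{\pm1}$ by regularity. (If $\ha=\ve_i$, take $f=q_\al^{-1}$, $g=-1$.)

Extend $\tau$ to $\Q R$ and put $z_i=\tau(\ve_i)$. Let $m(z)$ be the multiplicity of $z$ in the list $z_1^{\pm1},\dots,z_n^{\pm1}$. The roots proportional to the $\ve_i$ contribute $m(f)+m(g)-m(1)-m(-1)$ to $o(\Sigma)$. Each index $i$ contributes at most $1$ to
$$L=m(f)+m(g)-\tfrac12m(1)-\tfrac12m(-1),$$
so $L\le n$. This settles the case $q=1$. Let $q\ne1$. The numbers of roots $\pm\ve_i\pm\ve_j$ on which $\tau$ takes the values $q$ and $1$ are, respectively,
$$\tfrac12\sum_zm(z)m(qz)-\tfrac12\sum_{z^2=q}m(z),\qquad
\tfrac12\Bigl(\sum_zm(z)^2-m(1)-m(-1)\Bigr)-n .$$
Therefore
$$o(\Sigma)=n+L-\tfrac14\sum_z\bigl(m(z)-m(qz)\bigr)^2-\tfrac12\sum_{z^2=q}m(z)\le2n .$$
Suppose equality holds. Then the support of $m$ lies in $\{f^{\pm1},g^{\pm1}\}$, is stable under multiplication by $q$, and contains no square root of $q$. Take $z$ in the support. Two of $q^{-1}z,z,qz$ must be equal or mutually inverse. They are distinct since $q^2\ne1$, and two consecutive ones cannot be inverse since the support contains no square root of $q$. Hence $z^2=1$. The same applies to $qz$, which contradicts $q^2\neq1$. \qed

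\medskip
For a dominant weight $\la\in P$ let $S_\la$ be the sum of the $\theta_\nu$ over the orbit $W_0\la$. Let $\omega_1,\dots,\omega_n$ be the fundamental weights and $\chi_i=S_{\omega_i}$. Write $\nu\prec\la$ if $\la-\nu$ is a nonzero combination of simple roots with nonnegative rational coefficients.

The proof of the next result is an elementary version of the principle that a pluricanonical form determines its Kontsevich--Soibelman skeleton, see \cite{MN}. The form here is $(d\chi_1\wedge\dots\wedge d\chi_n)^2/\delta$.

\hd{Proposition 4.2.} Let $\psi$ be as in 3.3(a). There are an isomorphism $\mu:P'\to P$ of the based root systems $\hat R'$ and $\hat R$, and a character $\tau:P'\to k^*$, such that for all dominant $\la\in P'$,
\begin{equation}\label{tri}
\psi(S_\la)\in\tau(\la)S_{\mu(\la)}+\sum_{\nu\prec\mu(\la)}kS_\nu .
\end{equation}

\pf (1) Choose an injective linear map $y:\Q R\to\mathbb R$ which is positive on $\Pi$. Let $\K$ be the field of series $f=\sum_{x\in\Q R}f_x\theta_x$, $f_x\in k$, for which $\{-y(x)\mid f_x\neq0\}$ is well ordered. Let $v(f)$ be the minimum of this set, and call the corresponding term the leading term. The field $\K$ is algebraically closed \cite{Mc}. It has derivations $\partial_i$ with $\partial_i\theta_x=\langle x,\ha_i^\vee\rangle\theta_x$, and $v(\partial_if)\ge v(f)$.

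By integrality, $\psi$ extends to an injective homomorphism $\varphi:k[P']\to\K$. Write
$$\varphi(\theta_x)=\tau(x)\,\theta_{\mu(x)}\exp\xi(x),\qquad \tau(x)\in k^*,\quad\mu(x)\in\Q R,\quad v(\xi(x))>0.$$
Then $\tau$ is a character, and $\mu,\xi$ extend to linear maps on $\Q R'$. Since $\varphi$ is injective, $\xi$ is injective on $\ker\mu$. Our first aim is to show that $\ker\mu=0$.

\smallskip
(2) Write $\doteq$ for equality up to a factor in $k^*$. The Jacobian $\det(\partial_i\chi_j)$ is anti-invariant with highest weight $\sum\omega_i$, so it is the Weyl denominator $\Delta$ of $\hat R$. We have $\Delta^2\doteq\prod_{\al\in R}(\theta_{\ha}-1)$. As $\psi$ is an isomorphism of polynomial rings, the chain rule gives
$$\Delta\doteq\det\bigl(\partial_i\psi(\chi'_j)\bigr)\doteq\varphi(\Delta')F,\qquad
F=\det\bigl(\langle\mu(\omega_j'),\ha_i^\vee\rangle+\partial_i\xi(\omega_j')\bigr).$$
Together with $\varphi(\delta')\doteq\delta$, this yields
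$$F^2\doteq\prod_{\al\in R'}\varphi(G'_\al)\Big/\prod_{\al\in R}G_\al .$$
Now $v(G_\al)=0$ for $\al\in R$. For $\al\in R'$, the value $v(\varphi(G'_\al))$ is $0$ if $\mu(\al)\ne0$, and $o_\al v(\xi(\al))$ if $\mu(\al)=0$. For $\epsilon\geq0$ consider the subspace
$$V_\epsilon=\{x\in\ker\mu\mid v(\xi(x))>\epsilon\}.$$
Up to a constant, $F$ may be computed with any basis of $\Q R'$ in place of the $\omega_j'$. Take one adapted to the flag $(V_\epsilon)$. The column of a basis vector $x\in\ker\mu$ has entries of valuation at least $v(\xi(x))$. Hence
\begin{equation}\label{int}
\int_0^\infty2\dim V_\epsilon\,d\epsilon\le2v(F)=\int_0^\infty o(R'\cap V_\epsilon)\,d\epsilon .
\end{equation}

No component $\Sigma$ of $R'$ lies in $\ker\mu$. For otherwise $v(\psi(\sum_{\al\in\Sigma}\theta_\al))\ge0$, whereas every nonconstant element of $k[P]^{W_0}$ has negative valuation. So $R'\cap V_\epsilon$ has no component of type $F_4$ or $G_2$. By Lemma 4.1, $o(R'\cap V_\epsilon)<2\dim V_\epsilon$ whenever $V_\epsilon\ne0$. Since $V_\epsilon=\ker\mu$ for small $\epsilon$, \eqref{int} forces $\ker\mu=0$.

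\smallskip
(3) Composing $\varphi$ with an element of $W_0'$, we may assume that $y\circ\mu$ is positive on $\Pi'$. For dominant $\la$, the leading term of $\psi(S_\la)$ is then $\tau(\la)\theta_{\mu(\la)}$. Since $\psi$ is surjective, $\mu$ maps the monoid of dominant weights of $P'$ onto that of $P$. So it maps the fundamental weights bijectively to the fundamental weights.

Let $\mu_1$ arise from another choice of $y$. The weight $\mu_1(\omega_i')$ occurs in $\psi(\chi_i')$, so $y(\mu_1(\omega_i'))\le y(\mu(\omega_i'))$. The two sides have the same sum over $i$, namely $y(\sum\omega_i)$. Hence they are equal, and $\mu_1=\mu$. The possible $y$ are dense in the dominant chamber, so \eqref{tri} follows.

Finally, $y\mapsto y\circ\mu$ maps the dominant chamber into the dominant chamber. Applying the above to $\psi^{-1}$ we obtain $\mu^{-1}$, which has the same property. So $\mu$ matches the rays spanned by the simple roots. Number the weights so that $\mu(\omega_i')=\omega_i$, and write $\mu(\ha_i')=c\,\ha_j$ with $c>0$. Then $2=c\langle\ha_j,\ha_i^\vee\rangle$, whence $j=i$ and $c=1$. \qed

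\medskip
From now on we identify $P'$ with $P$ and $\hat R'$ with $\hat R$ by $\mu$. An automorphism satisfying \eqref{tri} with $\mu=1$ will be called \emph{triangular}, with leading coefficient $\tau$. For $J\subset\Pi$ let $W_J$ be the corresponding Weyl group and $P_J=P/\sum_{\al_i\notin J}\Z\omega_i$ its weight lattice. Let $\delta_J,\delta_J'\in k[P_J]^{W_J}$ be the products of the $n_\al$, respectively $n'_\al$, over the roots in $\Q J$.

\hd{Lemma 4.3.} There is a triangular automorphism $\psi_J$ of $k[P_J]^{W_J}$ with $\psi_J(\delta_J')\doteq\delta_J$. Its leading coefficient agrees with $\tau$ on the $\ha$, $\al\in J$.

\pf Grade $k[P]$ by a linear form which is zero on $J$ and positive on $\Pi\setminus J$. Both $\psi$ and $\psi^{-1}$ preserve the resulting filtration of $k[P]^{W_0}$. So $\psi$ induces an automorphism $\bar\psi$ of the algebra spanned by the top components of invariants. The top component of $S_\la$ is the $W_J$-orbit sum $S^J_\la$. Moreover, $\bar\psi(S_\la^J)-\tau(\la)S^J_\la$ is a combination of $S_\nu^J$ with $\nu$ dominant, $\nu\prec\la$ and $\la-\nu\in\Q J$.

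If $\la=\omega_i$ with $\al_i\notin J$, there is no such $\nu$, because $\nu-\la\prec0$ would be dominant for $J$. So $\bar\psi(\theta_{\omega_i})=\tau(\omega_i)\theta_{\omega_i}$ for these $i$. Inverting these elements, we extend $\bar\psi$ to $k[P]^{W_J}$.

Choose a character $\tau_0$ of $P$ which is trivial on $P\cap\Q J$ and agrees with $\tau$ on these $\omega_i$. Compose $\bar\psi$ with $\theta_x\mapsto\tau_0(x)^{-1}\theta_x$. The result fixes these $\theta_{\omega_i}$, and setting them equal to $1$ gives $\psi_J$. The top components of $\delta$ and $\delta'$ specialize to nonzero constant multiples of $\delta_J$ and $\delta'_J$. \qed

\section{Root systems of rank at most two}

In type $G_2$, let $p$ and $q$ be the parameters of the long and short roots. Put $\rho=r(p)^2$ and $z=(q+q^{-1}+2)^{-1}=(1-r(q)^2)/4$, and define
\begin{gather*}
I_1=\rho z^2,\qquad I_2=z-2z^2+\rho(5z-1),\\
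I_3=z(z-1+\rho)\bigl((1-z)^2-\rho(1-4z)\bigr).
\end{gather*}

\hd{Lemma 5.1.} Keep the situation of Lemma 4.3.

(a) All values of $\tau$ lie in $\C^*$.

(b) If $J$ has type $A_2$, with parameters $q$ and $q'$, then $r(q)^2=r(q')^2$.

(c) Let $J=\{\al,\beta\}$ have type $B_2$, with $\hat\beta$ long. Put $r_1=r(q_\al)$, $r_2=r(q_\beta)$, $r_0=r(q_\beta^*)$. The unordered pair $\{r_0^2r_1^2,\ r_1^2r_2^2\}$ is the same for $H$ and $H'$.

(d) If $J$ has type $G_2$, then $I_j=I_j'$ for $j=1,2,3$.

\pf We use $\psi_J$ and omit the subscript $J$.

\hd{Type $A_1$.} Here $\psi(x_\al)=\la x_\al+\kappa$ with $\la^2=\tau(\ha)$. By \eqref{AB}, $\la(A-B)=\pm(A'-B')$, and $A\ne B$. So $\tau(\ha)\in\C^*$ for all $\al\in\Pi$. As $P/\Z\hat R$ is finite, (a) follows.

\hd{Type $A_2$.} Let $t_1,t_2,t_3$ be the usual coordinates, with $t_1t_2t_3=1$, and put $\gamma=q+q^{-1}+2\neq0$. Then $\delta\doteq\prod_{i<j}((t_i+t_j)^2-\gamma t_it_j)$, and this product equals
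$$\chi_1^2\chi_2^2-\gamma(\chi_1^3+\chi_2^3)+(\gamma-1)(\gamma+2)\chi_1\chi_2-(\gamma-1)^3 .$$
Triangularity means $\psi(\chi_i)=\la_i\chi_i+\kappa_i$. The coefficients of $\chi_1\chi_2^2$ and $\chi_1^2\chi_2$ show that $\kappa_1=\kappa_2=0$. With $\la=\la_1\la_2$, the other coefficients give
$$\gamma'^2=\la\gamma^2,\quad(\gamma'-1)(\gamma'+2)=\la(\gamma-1)(\gamma+2),\quad(\gamma'-1)^3=\la^2(\gamma-1)^3 .$$
Write $r=r(q)$, so that $\gamma=4/(1-r^2)$. We find that
$$\frac{8(\gamma-1)(\gamma+2)}{\gamma^2}=9-r^4,\qquad\frac{256(\gamma-1)^3}{\gamma^4}=27-18r^4-8r^6-r^8$$
take the same values for $q$ and $q'$. Hence so do $r^4$, $r^6$ and $r^2$.

\hd{Type $B_2$.} Write $\hat R=\{\pm\ve_1\pm\ve_2,\pm2\ve_i\}$ and $x_i=\theta_{\ve_i}+\theta_{-\ve_i}$, so that $\chi_1=x_1+x_2$ and $\chi_2=x_1x_2$. Let $\gamma=q_\al+q_\al^{-1}+2$, and let $A,B$ belong to $\beta$. Then
$$\delta\doteq\bigl(\chi_1^2-\gamma\chi_2+\gamma(\gamma-4)\bigr)(\chi_2-A\chi_1+A^2)(\chi_2-B\chi_1+B^2).$$
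The divisor consists of a parabola and two lines. The map $\psi$ is affine, and $\psi(\chi_1)$ is an affine function of $\chi_1$. So $\psi$ matches the parabolas, and matches the lines in some order. On the parabola, $\chi_1$ is a coordinate, and the second factor is proportional to
$$(\chi_1-\gamma A/2)^2-\gamma(\gamma-4)(A^2-4)/4 .$$
The same holds for the third factor with $B$ in place of $A$. An affine substitution preserves the ratio of the discriminant of either quadratic to the squared difference of the two centers. Hence the unordered pair of numbers
$$\frac{\gamma-4}{\gamma}\cdot\frac{A^2-4}{(A-B)^2}=\frac{r_1^2(r_2+r_0)^2}4,\qquad
\frac{\gamma-4}{\gamma}\cdot\frac{B^2-4}{(A-B)^2}=\frac{r_1^2(r_2-r_0)^2}4$$
is the same for $H$ and $H'$. It determines the sum and the product of $r_0^2r_1^2$ and $r_1^2r_2^2$.

\hd{Type $G_2$.} Let $\chi_1,\chi_2$ be the sums over the short and the long roots. Then $\psi$ preserves the spaces $\langle1,\chi_1\rangle$ and $\langle1,\chi_1,\chi_2\rangle$. Write $\delta=\delta_1\delta_2$ as the product over the short and the long roots. Each factor is reduced by Corollary 3.2, and its zero set is the image of an irreducible curve $\theta_\al=\text{const}$. So both are irreducible. Their highest weights differ, hence $\psi(\delta'_i)\doteq\delta_i$.

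Take three short roots with sum zero. We parametrize the curve $\delta_2=0$ by giving them the values $p^{1/2}\zeta$, $p^{-1/2}\zeta$, $\zeta^{-2}$. With $\kappa=p^{1/2}+p^{-1/2}$ and $w=\zeta+\zeta^{-1}$, we have
$$\chi_1=w^2+\kappa w-2,\qquad\chi_2=\kappa(w^3-3w)+\kappa^2-2 .$$
Put $\eta=1+2w/\kappa$. Since $4/\kappa^2=1-\rho$, the two spaces above restrict to
\begin{equation}\label{span}
\langle1,\eta^2\rangle,\qquad\langle1,\eta^2,\eta^3+3\rho\eta\rangle .
\end{equation}
Thus $k[\eta]$ is the normalization of the curve. By \eqref{span}, $\psi$ induces a substitution $\eta'\mapsto\la\eta$ with $\rho'=\la^2\rho$.

Put $N=1/z$. The restriction of $\delta_1$ to the curve is proportional to $(w^2-N)(w^2-(N-2)\kappa w+\kappa^2+N(N-4))$, hence to
\begin{align*}
f(\eta)&=\bigl((\eta-1)^2-N(1-\rho)\bigr)\bigl((\eta-N+1)^2-\rho N(N-4)\bigr)\\
&=\eta^4-2N\eta^3+(1+I_2)N^2\eta^2-6I_1N^3\eta+I_3N^4 .
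\end{align*}
The corresponding quartic $f'$ satisfies $f'(\la\eta)=\la^4f(\eta)$. This gives $N'=\la N$, and then (d). \qed

\hd{Corollary 5.2.} In case (d), suppose that $p,q,p',q'$ are positive, or that $p=q$ and $p'=q'$, or that $p'=q'=1$. Then $r(p)^2=r(p')^2$ and $r(q)^2=r(q')^2$.

\pf In view of $I_1=I_1'$ it suffices to prove $z=z'$.

For positive parameters, $0<z\le\frac14$ and $I_1\ge0$. With $I_1$ fixed, $I_2=z-2z^2+I_1(5z^{-1}-z^{-2})$ has derivative $1-4z+I_1(2-5z)z^{-3}$. So it is strictly increasing on this interval.

For $p=q$ we have $\rho=1-4z$, and
$$I_1=z^2-4z^3,\qquad I_2=-1+10z-22z^2,\qquad I_3=45z^4-18z^3 .$$
Suppose $z\ne z'$. Then $I_2=I_2'$ gives $z+z'=\frac5{11}$, and $I_1=I_1'$ gives $z^2+zz'+z'^2=\frac5{44}$. Hence $z^2+z'^2=\frac5{242}$. But $I_3=I_3'$ gives $z^2+z'^2=\frac1{10}$, a contradiction.

For $p'=q'=1$ we get $\rho=0$ and $z-2z^2=\frac18$, so $z=\frac14$. \qed

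\medskip
The next statement is not needed for the theorems. It explains the role of $\tilde G_2$ in Theorem 1.5. The method is that of reflexive Morita equivalence, see \cite{RV}.

\hd{Proposition 5.3.} Let $W$ be the affine Weyl group of type $\tilde G_2$. Suppose that the subalgebras $H_L$ and $H'_L$ generated by the $T_s$, $s\in L$, are semisimple for all $L\subsetneq S$. Then Morita equivalence and derived equivalence of $H$ and $H'$ are each equivalent to $(I_1,I_2,I_3)=(I_1',I_2',I_3')$.

\pf Necessity follows from Corollary 3.2 and Lemma 5.1(d). Conversely, put $\la=N'/N$. By \eqref{span}, $\eta'\mapsto\la\eta$ defines a triangular isomorphism $\psi:Z'\to Z$ with $\psi(\delta_2')\doteq\delta_2$. Both $\delta_1$ and $\psi(\delta_1')$ lie in $\langle1,\chi_1,\chi_2,\chi_1^2\rangle$, which embeds in $\C[\eta]$. Since $f'(\la\eta)=\la^4f(\eta)$, they are proportional. Identify $Z'$ with $Z$ by $\psi$.

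For an $H$-module $M$, the complex with terms $\bigoplus_{|L|=j}H\otimes_{H_L}M$ $(0\le j\le3)$ and alternating natural maps is exact. Indeed, filter it by the length of minimal coset representatives. The graded piece of $w\in W$ is $M$ tensored with the complex of all subsets of the nonempty set $\{s\in S\mid ws>w\}$. The terms with $j\le2$ are projective, and the last term is $M$. So $H$ and $H'$ have global dimension at most two on either side.

Let $\fp\subset Z$ have height one. By \eqref{mat} with $\ell\le1$, the algebras $H_\fp$ and $H'_\fp$ are hereditary orders in split matrix algebras. So they are stabilizers of lattice chains \cite[\S39]{Re}, both of period $1+\ord_\fp\delta$. The maps from one chain to the other form an invertible $(H_\fp,H'_\fp)$-bimodule $M_\fp$. For $\delta\notin\fp$ we take $M_\fp=\Hom_Z(\Theta',\Theta)_\fp$. Then $M=\bigcap M_\fp$ and $M^*=\bigcap M_\fp^{-1}$ are reflexive $Z$-modules, as are $H$ and $H'$. Checking at each $\fp$, we get
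$$M=\Hom_H(M^*,H)=\Hom_{H'}(M^*,H'),$$
and $H,H'$ are each other's centralizers on $M$. A dual module is a second syzygy, so $M$ is projective on both sides. Hence it gives a Morita equivalence. \qed

\hd{5.4.} The semisimplicity assumption holds if $p,q\ne-1$ and none of $p,q,pq,p/q$ has order $3$, by the formulas for Schur elements in \cite[\S8.3]{GP}. Take $(p+p^{-1},q+q^{-1})$ equal to $(-\frac65,1)$ and to $(0,-\frac12)$. Then $(\rho,z)$ is $(-4,\frac13)$ and $(-1,\frac23)$, and both give
$$(I_1,I_2,I_3)=(-\tfrac49,-\tfrac{23}9,\tfrac{112}{81}).$$
These two algebras are Morita equivalent, although $(*)$ fails.

\section{Proof of the theorems}

Isomorphic algebras are Morita equivalent, and Morita equivalent algebras are derived equivalent. In each theorem the condition on the parameters gives an isomorphism, by Lemma 2.1. (In Theorem 1.5 note that $\sigma(\Omega')=\Omega$, since $\Omega$ is the normalizer of $S$.) So we assume that $H$ and $H'$ are derived equivalent, and deduce this condition.

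By Corollary 3.2, either both parameter functions are regular or neither is. The latter can occur only in Theorem 1.2, where it means $p=q=-1$. We may therefore use 3.3, Proposition 4.2 and Lemma 5.1.

\hd{Proof of Theorem 1.2.} For $d=0$ there is nothing more to prove. If $d=2$, then $\Pi$ has a subset of type $A_2$ or $G_2$, and $r(p)^2=r(q)^2$ by Lemma 5.1(b) or Corollary 5.2. If $d=4$, take a subset of type $B_2$. The pair in Lemma 5.1(c) is $\{0,r(q)^4\}$ or $\{r(q)^4,r(q)^4\}$ for $H_q$, and likewise for $H_p$. Hence $r(p)^4=r(q)^4$. \qed

\medskip
The following facts are read off from the affine Coxeter graphs. Consider a component of $S$ not of type $\tilde G_2$.

(1) If $m_{st}=3$, then $s$ is conjugate to $s_\al$ for some $\al$ in a subset $J\subset\Pi$ of type $A_2$. So $c_{st}$ is the number in Lemma 5.1(b).

(2) If the component has a bond of label $4$, its simple roots contain a subset $J$ of type $B_2$. For $\tilde C_n$ with non-conjugate ends, the pair in Lemma 5.1(c) consists of the numbers $c_{st}$ of the two such bonds. In all other cases it is $\{0,c_{st}\}$, where $(s,t)$ is any edge of label $4$.

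\hd{Proof of Theorem 1.4.} Take $q'=1$. By (1), (2), Lemma 5.1 and Corollary 5.2, all $c_{st}$ vanish. \qed

\hd{Proof of Theorem 1.5.} Let $x\in X'$ be dominant. Its orbit sum $\theta_{x^0}S_{\bar x}$ lies in $Z'$, so its image under $\psi$ lies in $\C[X]$. By \eqref{central}, \eqref{tri} and Lemma 5.1(a), the coefficient of $\theta_{\mu(\bar x)}$ in this image lies in $\C^*\theta_{\mu_0(x^0)}$. Hence $\mu_0(x^0)+\mu(\bar x)\in X$. Dominant elements generate $X'$, and the same argument applies to $\psi^{-1}$. So $\mu_0\oplus\mu$ is an isomorphism $X'\to X$.

This isomorphism intertwines the Weyl groups and matches the based root systems $\hat R'$ and $\hat R$. By our normalization, $R$ consists of the primitive vectors of $X$ on the rays of $\hat R$, and likewise for $R'$. We thus have an isomorphism of based root data, and hence an isomorphism $\sigma:W'\to W$ with $\sigma(S')=S$.

By (1), (2), Lemma 5.1 and Corollary 5.2, $\sigma$ preserves the numbers $c_{st}$, with one possible exception: it may interchange the two numbers of label $4$ in a component $\tilde C_n$ with non-conjugate ends. By 1.6 such a component generates a direct factor of $W$. Composing $\sigma$ with the graph automorphisms of these factors where necessary, we obtain $(*)$. \qed

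\end{document}
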